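\documentclass[10pt]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\usepackage[round]{natbib}
\parskip\medskipamount

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The mixing time of the transvection walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
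\maketitle

\begin{abstract}
The transvection walk moves on the invertible $n\times n$ matrices over $\F$ by adding one randomly chosen row to another. Its total-variation mixing time has been known to lie between constant multiples of $n^2/\log n$ and $n^2\log n$. We show that it is of order $n^2/\log n$, which is the order of the diameter of the underlying Cayley graph. The proof adapts the \emph{twin permutations} introduced by \citet{CP} for exclusion processes on hypergraphs. By comparing each history of the walk with a twin history, we reduce the growth of entropy of all $n$ columns to that of $\log^2 n$ columns.
\end{abstract}

\section{Introduction}

Let $\cG=\mathrm{GL}_n(\F)$ be the group of invertible $n\times n$ matrices over the field with two elements. Start from the identity matrix and repeat the following:
\begin{enumerate}
\item choose an ordered pair $(i,j)$ of distinct indices, uniformly and independently of the past;
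\item add row $i$ (the \emph{source}) to row $j$ (the \emph{target}).
\end{enumerate}
This operation is left multiplication by the elementary transvection $E_{ji}=\mathrm{Id}+e_je_i^\top$. We write $g_t$ for the matrix obtained after $t$ steps and $\mu_t$ for its law, and call $(g_t)_{t\ge0}$ the \emph{transvection walk}. With $U$ the uniform measure on $\cG$, set
\[
d(t):=\|\mu_t-U\|_{\mathrm{TV}},\qquad T_{\mathrm{mix}}(\eps):=\min\{t:\,d(t)\le\eps\}.
\]
Logarithms and entropies are to base 2 throughout. We prove the following.

\begin{thm}\label{T:main}
There is a universal constant $C$ such that, for every fixed $c<1/2$, as $n\to\infty$,
\[
d\big(\lfloor cn^2/\log n\rfloor\big)\to1\qquad\text{and}\qquad d\big(\lceil Cn^2/\log n\rceil\big)\to0.
\]
In particular $T_{\mathrm{mix}}(\eps)$ is of order $n^2/\log n$ for every fixed $\eps\in(0,1)$.
\end{thm}

\begin{rmk}
The first limit is a well-known counting bound, and the new statement is the second. The two together give pre-cutoff. We do not determine the best $C$ or whether there is cutoff. The lazy and continuous-time walks also mix in time of order $n^2/\log n$, as one sees by conditioning on the number of steps taken.
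\end{rmk}

\begin{rmk}\label{R:L2}
The theorem is false for the $L^2$ distance. The first row of $g_t$ equals $e_1^\top$ with probability at least $(1-1/n)^t$, whereas under $U$ this has probability $1/(2^n-1)$. The $L^2$ mixing time is therefore at least of order $n^2$, and no argument that bounds it can give Theorem~\ref{T:main}.
\end{rmk}

\subsection{Motivation and earlier work}

The transvection walk is the product replacement chain on bases of $\F^n$. It also describes a random circuit of CNOT gates on $n$ bits, so its mixing time is the size at which such a circuit computes a nearly uniform invertible linear map.

The problem of determining this time goes back to \citet{DSC}, who obtained an upper bound of order $n^4$. \citet{Kas} showed that the spectral gap is of order $1/n$, which reduces this to $n^3$. A single column was shown by \citet{BP} to exhibit cutoff at time $\frac32 n\ln n$. For the whole matrix, the best upper bound of which we are aware comes from a logarithmic Sobolev inequality:

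\begin{thm}[\citealp{BH}]
There is a constant $C$ such that $T_{\mathrm{mix}}(1/4)\le Cn^2\log n$.
\end{thm}

\citet{BO} study the corresponding walk over $\mathbb Z_p$, also by way of logarithmic Sobolev inequalities. On the combinatorial side, the diameter of the Cayley graph is of order $n^2/\log n$ \citep{AHM,PMH}, and \citet{Chr} sharpened the counting bound by a factor of two. Theorem~\ref{T:main} says that randomly chosen row operations are within a constant factor as efficient as the best elimination algorithm.

Our starting point is an idea of \citet{CP}, who built on the chameleon process of \citet{Mor} and \citet{Oli}. They pair each random permutation with a twin that differs from it only on small groups of at most four particles, and so control the mixing of many particles by that of four.

Several other ingredients are borrowed. Section~\ref{S:few} uses the entropy inequality of \citet{KV}. The path count in Section~\ref{S:twin} follows the entropy approach to Sidorenko-type inequalities \citep{Sze}. In Section~\ref{S:tv}, the greedy removal of heavy sets is a density-restoring partition in the sense of \citet{GPW}, and the use of large dimensions goes back to \citet{SX}. The principle that a measure on $\cG$ with no heavy marginals has small Fourier coefficients is due to \citet{EKL}; we prove the weak form that we need from scratch. Representation theory is also used to pass from marginals to a full law in recent work on the Thorp shuffle \citep{Jia,OAI}. Finally, the role of the variance of the log-density in mixing was brought out by \citet{Sal}.

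\subsection{Heuristics and outline of the proof}

We assume from now on that $n$ is sufficiently large, and set
\[
k:=\lceil\log^2n\rceil.
\]
An \emph{$r$-frame} is an $n\times r$ matrix over $\F$ of rank $r$. If $X$ is an $r$-frame then $(g_tX)_{t\ge0}$ is a Markov chain on $r$-frames; for example, it may be $r$ columns of $g_t$.

A uniform element of $\cG$ has entropy about $n^2$, so we have to show that a typical step produces entropy of order $\log n$. For a small number of columns this can be seen directly. The rows then form a set of small bias in $\F^k$, and adding a random one of them is an efficient way to randomise the target.

\begin{lemma}\label{L:few}
For every $\eta>0$ there is a constant $A_0(\eta)$ such that, for all large $n$, every $k$-frame $X$ and every $s\ge A_0(\eta)\,n\log n$,
\[
H(g_sX)\ge(1-\eta)nk.
\]
\end{lemma}

This reasoning breaks down for $n$ columns, because the rows are then linearly independent. Twins bridge the gap. Insert one extra step into the history of the walk, $s$ steps before the end. The endpoint changes by a matrix of rank one, and this change is governed by just two vectors transported by the last $s$ steps. If those steps produce little entropy, the endpoint says little about them. Lemma~\ref{L:few} then shows that, given the endpoint, the rank-one change has almost maximal entropy. A typical endpoint thus has a huge number of typical twins, which is possible only if the entropy is already nearly maximal.

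\begin{lemma}\label{L:entropy}
For every $\eps>0$ there is a constant $A(\eps)$ such that the following holds for all large $n$. If $k\le r\le n/2$ or $r=n$, then for every $r$-frame $X$ and every $t\ge A(\eps)\,nr/\log n$,
\[
H(g_tX)\ge(1-\eps)nr.
\]
\end{lemma}

An entropy deficit of $\eps n^2$ is still enormous. We remove it by Fourier analysis on $\cG$, after discarding unlikely outcomes such as the one in Remark~\ref{R:L2}.

\begin{lemma}\label{L:tv}
There is a universal constant $K$ such that, for all $n\ge K$, all $\eps>0$ and all integers $T\ge Kn^2/\log n$ with $H(g_T)\ge(1-\eps)n^2$,
\[
d(65T)\le K\eps+K/\log n.
\]
\end{lemma}

These lemmas determine the order of the mixing time. To make the distance tend to zero we also use concentration of the quantity
\[
\iota_t:=-\log\mu_t(g_t),
\]
whose mean is $H(g_t)$.

\begin{lemma}\label{L:var}
$\Var(\iota_t)=O(tn^2)$, with a universal implied constant.
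\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We have $2^{n^2-2}\le|\cG|\le2^{n^2}$, and $\mu_t$ is supported on at most $n^{2t}$ matrices. This gives the first limit.

For the second, apply Lemma~\ref{L:entropy} with $r=n$ and $\eps=1/(8K)$, followed by Lemma~\ref{L:tv}. We obtain a time $T\ge Kn^2/\log n$, with $T=O(n^2/\log n)$, at which $d(T)\le1/4$. The set $\{g:\mu_T(g)>4/|\cG|\}$ has uniform measure at most $1/4$, and hence $\mu_T$-measure at most $1/2$. Thus $\P[\iota_T\ge n^2-4]\ge1/2$. By Chebyshev's inequality and Lemma~\ref{L:var},
\[
H(g_T)\ge n^2-4-\sqrt{2\Var(\iota_T)}=\big(1-O(1/\sqrt{\log n})\big)n^2.
\]
A second application of Lemma~\ref{L:tv} gives $d(65T)=O(1/\sqrt{\log n})$.
\end{proof}

Section~\ref{S:prelim} collects preliminaries. Section~\ref{S:low} proves a contraction estimate, which gives control of single columns and is used again at the end. Lemmas~\ref{L:few}, \ref{L:entropy} and~\ref{L:tv} are proved in Sections~\ref{S:few}, \ref{S:twin} and~\ref{S:tv} respectively. The appendix contains two routine proofs, including that of Lemma~\ref{L:var}.

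\section{Preliminaries}\label{S:prelim}

\subsection{The walk and its entropy}

Each $E_{ji}$ is an involution, and $E_{ji}^\top=E_{ij}$. It follows that $\mu_t$ is invariant under $g\mapsto g^\top$, and that the process $(g_t^{-\top})_{t\ge0}$ of inverse transposes is again a transvection walk.

If $Z$ is a random frame and $h\sim\mu_s$ is independent of $Z$, then $H(hZ\mid h)=H(Z)$. Hence, with $I$ denoting mutual information,
\begin{equation}\label{e:gain}
H(hZ)-H(Z)=I(h;hZ)\in[0,2s\log n].
\end{equation}
In particular $H(g_tX)$ is non-decreasing in $t$.

\begin{prop}[\citealp{KV}]\label{P:KV}
Let $Z,\xi_1,\dots,\xi_m$ be independent elements of a finite abelian group, with the $\xi_a$ identically distributed. Then
\[
H(Z+\xi_1+\dots+\xi_m)-H(Z)\le m\big(H(Z+\xi_1)-H(Z)\big).
\]
\end{prop}
\begin{proof}
The increment due to $\xi_a$ equals $I(\xi_a;Z+\xi_1+\dots+\xi_a)$. By data processing this is at most $I(\xi_a;Z+\xi_a)=H(Z+\xi_1)-H(Z)$.
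\end{proof}

We shall also use the fact that
\begin{equation}\label{e:neg}
\P[L<-x]\le2^{-x}\text{ for all }x>0\quad\Longrightarrow\quad\E L^+\le\E L+2.
\end{equation}
Suppose that $Z$ has law $p$ on a set of size at most $2^b$. Applying \eqref{e:neg} to $L=\log(2^bp(Z))$ and using Markov's inequality, we get for every $a>0$ that
\begin{equation}\label{e:heavy}
\P\big[p(Z)>2^{a-b}\big]\le\frac{b-H(Z)+2}{a}.
\end{equation}

\subsection{Representations and their levels}

Let $\cH_r$ be the space of real functions on $\F^{n\times r}$, with the inner product given by counting measure. The group acts on it by $\pi_r(g)f(X)=f(g^{-1}X)$. The Fourier transform
\[
\hat f(\chi):=2^{-nr/2}\sum_X(-1)^{\operatorname{tr}(\chi^\top X)}f(X)
\]
is an isometry of $\cH_r$, and it satisfies
\begin{equation}\label{e:dual}
\widehat{\pi_r(g)f}=\pi_r(g^{-\top})\hat f.
\end{equation}
Let $\cH_r^\circ$ be the invariant subspace of those $f$ for which both $f$ and $\hat f$ are supported on $r$-frames.

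The \emph{level} of an irreducible complex representation $\pi$ of $\cG$ is the least $r$ such that $\pi$ occurs in the complexification of $\cH_r$. Only the trivial representation has level 0. Every level is at most $n$, since $\cH_n$ contains the regular representation.

Suppose that $\pi$ has level $r\ge1$. Each orbit of $n\times r$ matrices of rank $j<r$ is a copy of the set of $j$-frames, so functions on that orbit involve only levels at most $j$. By \eqref{e:dual} the same holds when $g$ acts as $g^{-\top}$. Therefore $\pi$ occurs in the complexification of $\cH_r^\circ$.

We need one substantial result from representation theory. It is the case $q=2$ of bounds for $\mathrm{GL}_n(q)$; in this case there are no non-trivial linear characters.

\begin{prop}[{\citealp[Theorem 1.2]{GLT}}]\label{P:GLT}
Let $\pi$ have level $r$. Then $\dim\pi\ge2^{r(n-r)}$, and if $r\ge n/2$ then $\dim\pi\ge2^{n^2/4-2}$. In particular $\dim\pi\ge2^{nr/4-2}$ in all cases.
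\end{prop}

For a non-negative measure $\lambda$ on $\cG$ we write $|\lambda|$ for its mass, and put
\[
\pi(\lambda):=\sum_g\lambda(g)\pi(g),\qquad\sigma_r(\lambda):=\max\{\|\pi(\lambda)\|_{\mathrm{op}}:\ \pi\text{ has level }r\}.
\]
Then $\sigma_r$ is submultiplicative under convolution and $\sigma_r(\lambda)\le|\lambda|$. Moreover $\sigma_r(\lambda)$ is at most the norm of $\pi_r(\lambda)$ on $\cH_r^\circ$.

\begin{prop}\label{P:planch}
If $0\le\kappa\le\mu_t$ pointwise, then
\[
d(t)\le1-|\kappa|+\Big(\sum_{r=1}^n4^{nr}\sigma_r(\kappa)^2\Big)^{1/2}.
\]
\end{prop}
\begin{proof}
The triangle inequality gives $d(t)\le1-|\kappa|+\|\kappa-|\kappa|U\|_1$. By the Cauchy--Schwarz inequality and Plancherel's formula, the square of the last term is at most $\sum_{\pi\neq1}(\dim\pi)^2\|\pi(\kappa)\|_{\mathrm{op}}^2$. The dimensions of the representations of level $r$ add up to at most $\dim\cH_r=2^{nr}$.
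\end{proof}

\subsection{Lopsided vectors}

Write $|x|$ for the number of ones in $x\in\F^n$. Let $\cS$ be the set of \emph{lopsided} vectors, meaning those with fewer than $n/100$ ones or fewer than $n/100$ zeros. Then $|\cS|\le2^{n/10}$. The next lemma is proved in the appendix.

\begin{lemma}\label{L:escape}
There exist $s_0=O(n\log n)$ and a measure $\nu_0\le\mu_{s_0}$ with $|\nu_0|\ge1-n^{-5}$ such that, for every $x\ne0$,
\[
\nu_0\{g:gx\in\cS\}\le2^{-n/3}\qquad\text{and}\qquad\nu_0\{g:g^{-\top}x\in\cS\}\le2^{-n/3}.
\]
\end{lemma}

\section{Contraction at low levels}\label{S:low}

The spectral gap gives a contraction by only a power of $n$ in $n\log n$ steps. We show that the contraction becomes exponentially strong once an unlikely event is removed. We write $X(j)$ for row $j$ of a matrix $X$, and $X(-j)$ for the matrix formed by the other rows.

\begin{lemma}\label{L:low}
There exist a universal $c_0>0$, a time $s_1=O(n\log n)$ and a measure $\nu\le\mu_{s_1}$ with $|\nu|\ge1-n^{-5}$ such that
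\[
\|\pi_r(\nu)f\|\le2^{-c_0n}\|f\|\qquad\text{for all }1\le r\le n/6\text{ and }f\in\cH_r^\circ.
\]
\end{lemma}
\begin{proof}
Set $m=\lfloor n/200\rfloor$, $s_1=s_0+m$ and $\nu=\mu_m*\nu_0$. Take $f\in\cH_r^\circ$ with $\|f\|=1$, and let $f_1=\pi_r(\nu_0)f$. Define
\[
B:=\{X\in\F^{n\times r}:\ Xa\in\cS\text{ for some }a\in\F^r\setminus\{0\}\}.
\]
If $X$ is an $r$-frame, then Lemma~\ref{L:escape} and a union bound over $a$ give $\nu_0\{g:gX\in B\}\le2^{-n/6}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:offB}
\|\one_Bf_1\|^2\le\sum_Xf(X)^2\,\nu_0\{g:gX\in B\}\le2^{-n/6}.
\end{equation}
In the same way, using \eqref{e:dual}, we have $\|\one_B\hat f_1\|^2\le2^{-n/6}$.

Now consider the remaining $m$ steps. Let $S$ be the set of indices that are not the target of any of them. Call a step \emph{free} if its source lies in $S$ and its target is neither the source nor the target of another step. Let $J$ be the set of targets of free steps. A free step commutes with all the other steps, and changing its source within $S$ does not alter which steps are free.

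Condition on all the targets, on which steps are free, and on the sources of the steps that are not free. The sources of the free steps are then independent and uniform on $S$. Consequently
\begin{equation}\label{e:Q}
\|\pi_r(\mu_m)f_1\|^2\le\E\|Qf_1\|^2,\qquad\text{where }Q:=\prod_{j\in J}\Big(\frac1{|S|}\sum_{i\in S}\pi_r(E_{ji})\Big).
\end{equation}
After a Fourier transform in the rows of $J$ alone, $Q$ becomes multiplication by
\[
\prod_{j\in J}\Big(\frac1{|S|}\sum_{i\in S}(-1)^{\chi(j)\cdot X(i)}\Big).
\]
Suppose that, for every $a\ne0$, the vector $Xa$ has at least $n/200$ zeros and at least $n/200$ ones in $S$. This condition depends only on the rows in $S$, and it holds for every $X\notin B$ because $|S|\ge n-m$. Under it, each factor with $\chi(j)\ne0$ has modulus at most $0.99$. Writing $N_J(\chi)$ for the number of non-zero rows of $\chi$ in $J$, we deduce from Parseval's identity that
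\begin{equation}\label{e:Q2}
\|Qf_1\|^2\le\|\one_Bf_1\|^2+\sum_\chi0.99^{2N_J(\chi)}\hat f_1(\chi)^2.
\end{equation}

List the $2m$ indices of the $m$ steps in order. Each repeats an earlier index with conditional probability at most $1/99$. So with probability $1-e^{-\Omega(n)}$ there are at most $m/4$ repetitions. In that case at least $m/2$ steps share no index with another step, and $|J|\ge m/2$. By symmetry, $J$ is a uniform subset of $\{1,\dots,n\}$ given its size.

Any $\chi\notin B$ has at least $n/100$ non-zero rows. The standard tail bound for sampling without replacement therefore gives $\E[0.99^{2N_J(\chi)}]\le e^{-\Omega(n)}$ for such $\chi$. Taking expectations in \eqref{e:Q2} and using \eqref{e:offB} and \eqref{e:Q}, we obtain
\[
\|\pi_r(\nu)f\|^2\le2\cdot2^{-n/6}+e^{-\Omega(n)}.\qedhere
\]
\end{proof}

\begin{cor}\label{C:one}
There exists $s_2=O(n\log n)$ such that, for every $t\ge s_2$, every $r$-frame $X$ and every $F\subseteq\F^n$,
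\[
\P\big[g_tXa\in F\text{ for some }a\ne0\big]\le O(n^{-5})+2^{r+1-n}|F|.
\]
\end{cor}
\begin{proof}
Let $M=\lceil2/c_0\rceil$, $s_2=Ms_1$ and $\nu'=\mu_{t-s_2}*\nu^{*M}$. Then $\nu'\le\mu_t$ and $|\nu'|\ge1-Mn^{-5}$. For $x\ne0$, the point mass at $x$ is the uniform distribution on non-zero vectors plus an element of $\cH_1^\circ$ of norm at most 1. Hence, for every $y$,
\[
\nu'\{g:gx=y\}\le\frac1{2^n-1}+2^{-2n}\le2^{1-n}.
\]
Now sum over $x=Xa$ and $y\in F$.
\end{proof}

\section{From one column to $\log^2n$ columns}\label{S:few}

\begin{proof}[Proof of Lemma~\ref{L:few}]
Fix $t\ge s_2$ and write $Z=g_tX$. Say that $Z(-j)$ is \emph{balanced} if
\[
\Big|\frac1{n-1}\sum_{i\ne j}(-1)^{Z(i)\cdot a}\Big|\le n^{-1/4}\qquad\text{for all }a\in\F^k\setminus\{0\}.
\]
The set $F=\{x:\ ||x|-n/2|>n^{2/3}\}$ has size at most $2^{n+1}e^{-2n^{1/3}}$. Corollary~\ref{C:one} thus shows that $Z(-j)$ is balanced for every $j$, except with probability $b=o(1)$, uniformly in $t$ and $X$.

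Given $Z(-j)$, let $\xi_1,\xi_2,\dots$ be independent uniform choices among its rows, independent of $Z(j)$. Conditioning on the target of the next step can only reduce entropy, so
\begin{equation}\label{e:step}
H(g_{t+1}X)-H(Z)\ge\frac1n\sum_{j=1}^n\Big(H\big(Z(j)+\xi_1\mid Z(-j)\big)-H\big(Z(j)\mid Z(-j)\big)\Big).
\end{equation}
Let $m=\lceil2k/\log n\rceil$, and condition on a balanced value of $Z(-j)$. The non-trivial Fourier coefficients of the law of $Z(j)+\xi_1+\dots+\xi_m$ have modulus at most $n^{-m/4}$. Its collision probability is therefore at most $2^{-k}(1+2^kn^{-m/2})\le2^{1-k}$, and its entropy is at least $k-1$. Apply Proposition~\ref{P:KV} for each value of $Z(-j)$ and average. This shows that the $j$th summand in \eqref{e:step} is at least
\[
\frac1m\Big(k-1-bk-H\big(Z(j)\mid Z(-j)\big)\Big).
\]
The chain rule gives $\sum_jH(Z(j)\mid Z(-j))\le H(Z)$. Hence the deficit $D_t:=nk-H(g_tX)$ satisfies
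\[
D_{t+1}\le D_t-\frac{D_t-n-bnk}{nm}.
\]
It follows that $D_{s_2+t}\le nk\,e^{-t/(nm)}+n+bnk$ for all $t\ge0$. Since $s_2$ and $nm$ are both $O(n\log n)$, and $n+bnk=o(nk)$, the lemma follows.
\end{proof}

\section{From $\log^2n$ columns to $n$ columns}\label{S:twin}

In this section we prove Lemma~\ref{L:entropy}. Fix an $r$-frame $X$, where $k\le r\le n/2$ or $r=n$. Fix also $\eta>0$, set $s=\lceil A_0(\eta)\,n\log n\rceil$, and let $t\ge s_2$.

\subsection{Twin histories}

\begin{defn}
Let $Z=g_tX$, let $h$ have law $\mu_s$, and let $(\bi,\bj)$ be a uniform pair of distinct indices, these three being independent. The \emph{endpoint} $Y$ and its \emph{twin} $\tilde Y$ are
\[
Y:=hZ,\qquad\tilde Y:=hE_{\bj\bi}Z.
\]
\end{defn}

Thus $Y$ and $\tilde Y$ have the laws of $g_{t+s}X$ and $g_{t+s+1}X$. If we put
\[
u:=he_{\bj},\qquad v:=h^{-\top}e_{\bi},\qquad w:=Z^\top e_{\bi},
\]
then $w$ is row $\bi$ of $Z$, and
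\begin{equation}\label{e:twin}
\tilde Y=Y+uw^\top,\qquad w=Y^\top v.
\end{equation}
By \eqref{e:gain}, the entropy produced by the last $s$ steps is
\[
\Gamma:=H(g_{t+s}X)-H(g_tX)=I(h;Y).
\]
The next lemma is the heart of the argument. The information $\Gamma$ has to be shared among $k$ nearly independent columns of $h$, so each column receives only about $\Gamma/k$ of it.

\begin{lemma}\label{L:twin}
Let $\Delta:=2\eta n+(2\Gamma+n)/k+2\log n$. Then
\[
\min\big\{H(u,w\mid Y),\,H(u,w\mid\tilde Y)\big\}\ge n+r-\Delta.
\]
\end{lemma}
\begin{proof}
For distinct indices $j_1,\dots,j_k$, subadditivity and Lemma~\ref{L:few} give
\[
\sum_{b=1}^kH(he_{j_b}\mid Y)\ge H(he_{j_1},\dots,he_{j_k})-I(h;Y)\ge(1-\eta)nk-\Gamma.
\]
Lemma~\ref{L:few} applies equally to $h^{-\top}$, and conditioning on one further vector costs at most $n$ bits. So for every $j$ and all distinct $i_1,\dots,i_k$ different from $j$,
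\[
\sum_{b=1}^kH(h^{-\top}e_{i_b}\mid he_j,Y)\ge(1-\eta)nk-\Gamma-n.
\]
Average these two inequalities over all choices of indices. Since $(\bi,\bj)$ is independent of $(h,Y)$, we find that
\[
H(u,v\mid Y)\ge H(u,v\mid Y,\bi,\bj)\ge2n-2\eta n-(2\Gamma+n)/k.
\]
The matrix $Y$ has rank $r$, so by \eqref{e:twin} there are $2^{n-r}$ values of $v$ compatible with given $Y$ and $w$. Therefore
\[
H(u,w\mid Y)\ge n+r-\Delta+2\log n.
\]
Finally, the triples $(u,w,Y)$ and $(u,w,\tilde Y)$ determine each other, and $H(\tilde Y)\le H(Y)+2\log n$ by \eqref{e:gain}. Hence $H(u,w\mid\tilde Y)\ge H(u,w\mid Y)-2\log n$.
\end{proof}

\subsection{Chains of twins}

\begin{lemma}\label{L:chain}
Fix $\beta\in(0,1/100]$. For all large $n$,
\[
H(Y)\ge(1-2\beta)nr-5r\Delta/\beta^2.
\]
\end{lemma}
\begin{proof}
Let $\ell=2\lceil2r/\beta^2\rceil$, so that $\ell\le5r/\beta^2$. We build a Markov chain that passes back and forth between endpoints and twins. Let $Y_0$ have the law of $Y$, and for $a=1,\dots,\ell$ proceed as follows:
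\begin{itemize}
\item if $a$ is odd, sample $(Z_a,\bi_a,u_a,w_a)$ from the law of $(Z,\bi,u,w)$ given $Y=Y_{a-1}$;
\item if $a$ is even, sample $(u_a,w_a)$ from the law of $(u,w)$ given $\tilde Y=Y_{a-1}$.
\end{itemize}
In both cases set $Y_a=Y_{a-1}+u_aw_a^\top$. By \eqref{e:twin}, $Y_a$ has the law of $\tilde Y$ for odd $a$, and the law of $Y$ for even $a$.

Write $\mathbf u=(u_1,\dots,u_\ell)$ and $\mathbf w=(w_1,\dots,w_\ell)$. The chain rule and Lemma~\ref{L:twin} give $H(\mathbf u,\mathbf w\mid Y_0)\ge\ell(n+r-\Delta)$. Since $H(\mathbf w)\le\ell r$, it follows that
\[
H(\mathbf u\mid\mathbf w,Y_0)\ge\ell(n-\Delta).
\]
Let $m_a$ be the dimension of the span of $w_1,\dots,w_a$. Given $\mathbf w$, the matrix $Y_\ell-Y_0=\sum_au_aw_a^\top$ is a linear function of $\mathbf u$ whose kernel has dimension $n(\ell-m_\ell)$. Therefore
\begin{equation}\label{e:span}
H(Y)\ge H(Y_\ell\mid\mathbf w,Y_0)\ge\ell(n-\Delta)-n(\ell-\E m_\ell)=n\,\E m_\ell-\ell\Delta.
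\end{equation}

It remains to bound $\E m_\ell$ from below. Call a frame \emph{spread} if every subspace of $\F^r$ of dimension at most $(1-\beta)r$ misses at least $\beta n$ of its rows. When $r=n$ every frame is spread, as its rows are linearly independent. When $r\le n/2$, a frame $Z$ is spread provided that no vector $Zx$ with $x\ne0$ is lopsided, because every proper subspace lies in a hyperplane $x^\perp$. Corollary~\ref{C:one} with $F=\cS$ shows that this has probability $1-o(1)$.

For odd $a$, the frame $Z_a$ has the law of $Z$, and $w_a$ is its row $\bi_a$. The index $\bi_a$ is uniform and independent of $Z_a$ and of the earlier part of the chain. Hence
\[
\E[m_a-m_{a-1}]\ge\beta\,\P\big[m_{a-1}\le(1-\beta)r,\ Z_a\text{ is spread}\big]\ge\beta\big(\P[m_\ell\le(1-\beta)r]-o(1)\big).
\]
Summing over the $\ell/2$ odd values of $a$ and using $m_\ell\le r$, we get
\[
\P[m_\ell\le(1-\beta)r]\le\frac{2r}{\ell\beta}+o(1)\le\beta.
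\]
Thus $\E m_\ell\ge(1-2\beta)r$, and \eqref{e:span} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:entropy}]
We may assume that $\eps\le1/25$. Take $\beta=\eps/4$ and $\eta=\beta^3/20$. Starting at time $s_2$, consider $L=\lceil r/(\eta k)\rceil$ consecutive time intervals of length $s$. The total entropy produced in them is at most $nr$, so one of them, say $[t,t+s]$, has $\Gamma\le\eta nk$. For this interval $\Delta\le5\eta n$, and Lemma~\ref{L:chain} gives
\[
H(g_{t+s}X)\ge(1-2\beta)nr-25\eta nr/\beta^2\ge(1-\eps)nr.
\]
Since $r\ge k$, we have $t+s\le s_2+Ls=O_\eps(nr/\log n)$. The lemma follows because entropy is non-decreasing in time.
\end{proof}

\section{From entropy to total variation}\label{S:tv}

In this section we prove Lemma~\ref{L:tv}. Set
\[
\delta:=10^{-3},\qquad r_0:=\lceil n/\log^2n\rceil,\qquad A:=A(\delta/8),
\]
where $A(\cdot)$ is the constant from Lemma~\ref{L:entropy}.

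\begin{defn}\label{D:diffuse}
A measure $\lambda$ on $\cG$ with $|\lambda|\le1$ is \emph{diffuse} if:
\begin{enumerate}
\item $\lambda(g)\le2^{-(1-\delta)n^2}$ for every $g$;
\item for every $r_0\le r\le n/40$ and all $r$-frames $W$ and $X$, both $\lambda\{g:gW=X\}$ and $\lambda\{g:g^\top W=X\}$ are at most $2^{-(1-\delta)nr}$.
\end{enumerate}
\end{defn}

\subsection{Extracting a diffuse measure}

The second condition must hold for all frames at once, and there are far too many for a union bound. We show instead that any mass violating it makes the walk produce entropy quickly, which it can no longer do once its entropy is nearly maximal.

\begin{lemma}\label{L:trim}
Suppose that $T\ge An^2/\log n$ and $H(g_T)\ge(1-\eps)n^2$. Then there exist $t\in[T,2T)$ and a diffuse measure $\lambda\le\mu_t$ with
\[
|\lambda|\ge1-33\eps/\delta-O(1/\log n).
\]
\end{lemma}
\begin{proof}
For each $t\in[T,2T)$ we remove disjoint \emph{pieces} from $\cG$ greedily. Suppose that, for some $r_0\le r\le n/40$ and some $r$-frames $W$ and $X$, the part of $\{g:gW=X\}$ not yet removed has $\mu_t$-measure greater than $2^{-(1-\delta)nr}$. We then declare that part a piece and remove it. We continue until no such $r,W,X$ exist, and let $p_t$ be the total $\mu_t$-measure of the pieces.

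Fix a piece $P$, with its associated $r$, $W$ and $X$. Let $s=\lceil Anr/\log n\rceil\le T$, and let $h=g_{t+s}g_t^{-1}$, which is independent of $g_t$. Call a frame $X'$ \emph{light} if $\P[hX=X']\le2^{-(1-\delta/2)nr}$. By Lemma~\ref{L:entropy} and \eqref{e:heavy}, the frame $hX$ is light with probability at least $2/3$.

If $g\in P$ and $h'g=y$, then $h'X=yW$. Therefore
\begin{align*}
\E\big[2^{\iota_t-\iota_{t+s}};\ g_t\in P,\ hX\text{ light}\big]
&=\sum_{g\in P}\ \sum_{h':\,h'X\text{ light}}\mu_s(h')\,\mu_{t+s}(h'g)\\
&\le\sum_{y:\,yW\text{ light}}\mu_{t+s}(y)\,\P[hX=yW]\\
&\le2^{-(1-\delta/2)nr}\le2^{-\delta nr/2}\mu_t(P).
\end{align*}
Markov's inequality now gives
\begin{equation}\label{e:steep}
\P\big[\iota_{t+s}-\iota_t\ge\delta nr/4\ \big|\ g_t\in P\big]\ge\frac23-2^{-\delta nr/4}\ge\frac12.
\end{equation}
Put $\alpha=\delta/(8A)$, and call a time $t\in[T,2T)$ \emph{steep} if $\iota_{t+s}-\iota_t\ge\alpha s\log n$ for some $1\le s\le T$. Summing \eqref{e:steep} over the pieces shows that $t$ is steep with probability at least $p_t/2$.

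We next bound the number of steep times. Take the first steep time $t$, together with an interval $[t,t+s)$ witnessing it. Then take the first steep time not before $t+s$, and so on. The resulting intervals are disjoint, lie in $[T,3T)$ and cover all steep times. So the number of steep times is at most
\[
\frac1{\alpha\log n}\sum_{t=T}^{3T-1}(\iota_{t+1}-\iota_t)^+.
\]
For each $t$ we have
\[
\E\big[2^{\iota_t-\iota_{t+1}}\big]\le\sum_{\tau\in\cG}\mu_1(\tau)\sum_{g\in\cG}\mu_{t+1}(\tau g)=1,
\]
so \eqref{e:neg} applies to $\iota_{t+1}-\iota_t$. The expectation of $\sum_t(\iota_{t+1}-\iota_t)^+$ is thus at most $H(g_{3T})-H(g_T)+4T\le\eps n^2+4T$. It follows that some $t\in[T,2T)$ satisfies
\[
p_t\le\frac{2(\eps n^2+4T)}{\alpha T\log n}\le\frac{16\eps}{\delta}+\frac8{\alpha\log n}.
\]

For this $t$, obtain $\lambda$ from $\mu_t$ by deleting the pieces, their transposes, and all $g$ with $\mu_t(g)>2^{-(1-\delta)n^2}$. Then $\lambda$ is diffuse. The first two deletions cost at most $2p_t$, since $\mu_t$ is invariant under transposition. The third costs at most $(\eps n^2+2)/(\delta n^2)$ by \eqref{e:heavy}.
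\end{proof}

\subsection{Fourier coefficients of a diffuse measure}

We first show that a function which is small both pointwise and in Fourier space is almost orthogonal to every invariant function.

\begin{lemma}\label{L:inv}
Let $1\le m\le n/10$, and let $\Pi$ be the orthogonal projection of $\cH_m$ onto its $\cG$-invariant functions. Then, for every $f\in\cH_m$,
\[
\|\Pi f\|\le2^{m^2+nm/4}\max\{\|f\|_\infty,\|\hat f\|_\infty\}.
\]
\end{lemma}
\begin{proof}
For a subspace $R$ of $\F^m$, let $\psi_R\in\cH_m$ be $2^{-n\dim R/2}$ times the indicator of the matrices whose rows all lie in $R$. Two matrices are in the same $\cG$-orbit exactly when they have the same row space. Hence the unit vectors $\psi_R$ span the invariant functions.

We have $\langle\psi_R,\psi_{R'}\rangle=2^{-nj/2}$, where $j=\dim R+\dim R'-2\dim(R\cap R')$. Such an $R'$ is reached from $R$ in $j$ moves, each to a subspace or superspace whose dimension differs by one, and there are at most $2^m$ choices for each move. So every row of the Gram matrix has off-diagonal sum at most $\sum_{j\ge1}2^{(m-n/2)j}\le1/2$. The eigenvalues of the Gram matrix are then at least $1/2$, and
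\[
\|\Pi f\|^2\le2\sum_R\langle f,\psi_R\rangle^2.
\]
There are at most $2^{m^2}$ terms in this sum. Since $\hat\psi_R=\psi_{R^\perp}$, each of them satisfies
\[
|\langle f,\psi_R\rangle|\le\min\big\{2^{n\dim R/2}\|f\|_\infty,\ 2^{n(m-\dim R)/2}\|\hat f\|_\infty\big\}\le2^{nm/4}\max\{\|f\|_\infty,\|\hat f\|_\infty\}.\qedhere
\]
\end{proof}

\begin{lemma}\label{L:norm}
If $\lambda$ is diffuse, then $\sigma_r(\lambda)\le2^{-nr/16}$ for all $r_0\le r\le n$.
\end{lemma}
\begin{proof}
Write $N=2^{nr}$. The first part of Definition~\ref{D:diffuse} gives $\lambda\le2^{\delta n^2}U$.

Suppose first that $r>n/40$, and let $\pi$ have level $r$. By Plancherel's formula and Proposition~\ref{P:GLT},
\[
\|\pi(\lambda)\|_{\mathrm{op}}^2\le\frac{|\cG|\sum_g\lambda(g)^2}{\dim\pi}\le2^{\delta n^2+2-nr/4}\le N^{-1/8}.
\]

Now suppose that $r\le n/40$. Let $M=\pi_r(\lambda)$ and let $\sigma$ be the norm of $M$ on $\cH_r^\circ$; we may assume that $\sigma>0$. Choose a unit vector $f\in\cH_r^\circ$ with $M^*Mf=\sigma^2f$. For an $r$-frame $X$, the second part of Definition~\ref{D:diffuse} gives $\|M\one_X\|^2\le N^{-(1-\delta)}$, and so
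\[
\sigma^2|f(X)|=|\langle Mf,M\one_X\rangle|\le\sigma N^{-(1-\delta)/2}.
\]
By \eqref{e:dual} and the condition on transposes, the same bound holds for $\hat f$. Both $f$ and $\hat f$ vanish off the $r$-frames, so
\begin{equation}\label{e:flat}
\max\{\|f\|_\infty,\|\hat f\|_\infty\}\le\sigma^{-1}N^{-(1-\delta)/2}.
\end{equation}

Let $f'=Mf/\sigma$, a unit vector, and let $\phi(g)=\langle f',\pi_r(g)f\rangle$. Then $\sigma=\sum_g\lambda(g)\phi(g)$. Choose an even integer $q$ such that $m:=qr$ lies in $[n/20,n/10]$, and identify $\cH_r^{\otimes q}$ with $\cH_m$. By Jensen's inequality,
\[
\sigma^q\le\sum_g\lambda(g)\phi(g)^q\le2^{\delta n^2}\sum_gU(g)\phi(g)^q=2^{\delta n^2}\big\langle f'^{\otimes q},\Pi f^{\otimes q}\big\rangle\le2^{\delta n^2}\|\Pi f^{\otimes q}\|.
\]
Apply Lemma~\ref{L:inv} and \eqref{e:flat}, and take $q$th roots. Since $n^2/q\le20nr$ and $m^2/q\le nr/10$, we obtain
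\[
\sigma\le N^{20\delta+1/10+1/4}\cdot\sigma^{-1}N^{-(1-\delta)/2}.
\]
With $\delta=10^{-3}$ this gives $\sigma^2\le N^{-1/8}$, as required.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:tv}]
Let $K\ge A$. Take $t$ and $\lambda$ from Lemma~\ref{L:trim}, take $\nu$ from Lemma~\ref{L:low}, and set
\[
\kappa:=\lambda^{*32}*\nu^{*L},\qquad L:=\lceil2r_0/c_0\rceil.
\]
Then $\kappa\le\mu_{32t+Ls_1}$. Since $Ls_1=O(n^2/\log n)$, we have $32t+Ls_1\le65T$ provided that $K$ is large enough. Moreover,
\[
1-|\kappa|\le32(1-|\lambda|)+Ln^{-5}=O(\eps+1/\log n).
\]
For $1\le r<r_0$, Lemma~\ref{L:low} gives $\sigma_r(\kappa)\le2^{-c_0nL}\le4^{-nr}$. For $r\ge r_0$, Lemma~\ref{L:norm} gives $\sigma_r(\kappa)\le4^{-nr}$ as well. Proposition~\ref{P:planch} and the monotonicity of $d$ now yield
\[
d(65T)\le O(\eps+1/\log n)+\Big(\sum_{r\ge1}4^{-nr}\Big)^{1/2}.
\]
All implied constants are universal, so the lemma follows on increasing $K$.
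\end{proof}

\appendix
\section{Remaining proofs}

\begin{proof}[Proof of Lemma~\ref{L:escape}]
Let $s_0=2\lceil100n\log n\rceil$, and call a vector \emph{central} if its weight lies in $[n/10,9n/10]$. For $x\ne0$, the weight $W_t=|g_tx|$ is a birth-and-death chain on $\{1,\dots,n\}$. From state $W$ it moves up and down with respective probabilities
\[
\frac{W(n-W)}{n(n-1)}\qquad\text{and}\qquad\frac{W(W-1)}{n(n-1)}.
\]
We claim that, with probability at least $1-n^{-6}$, every non-zero vector is central at some time in $[0,s_0]$. A vector for which this fails has weight below $n/10$ throughout, or above $9n/10$ throughout.

Above $9n/10$ the two transition probabilities are at most $0.1$ and at least $0.8$ respectively. So the expectation of $2^W$ is multiplied by at most $0.7$ at each step. A union bound shows that some vector stays above $9n/10$ with probability at most $4^n0.7^{s_0}$.

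For low weights, fix $w\ge1$ and let $\varphi(W)=\binom{W+w}{w}^{-1}$. Then
\[
\frac{\varphi(W+1)}{\varphi(W)}=1-\frac w{W+w+1},\qquad\frac{\varphi(W-1)}{\varphi(W)}=1+\frac wW.
\]
For $w\le W<n/10$, the expected relative change of $\varphi$ in one step is therefore at most
\[
\frac w{n(n-1)}\Big(W-\frac{n-W}3\Big)\le-\frac w{5n}.
\]
Also $n^{-w}\le\varphi\le1$ on this range. Hence the chain started at $w$ stays in $[w,n/10)$ for $s_0/2$ steps with probability at most $n^we^{-ws_0/(10n)}\le n^{-19w}$.

Suppose that some non-zero vector stays below $n/10$ throughout. Consider a time at which its weight is smallest, and call that weight $w$. From this time it stays in $[w,n/10)$ for $s_0/2$ steps, either forwards or backwards. The reversed steps are again independent uniform elementary transvections. A union bound over the time, over $w$ and over the vector at that time bounds the probability of this event by $(s_0+1)\sum_{w\ge1}n^wn^{-19w}$. This proves the claim.

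Let $\Omega$ be the event that the conclusion of the claim holds for both $(g_t)$ and $(g_t^{-\top})$, and put $\nu_0(g)=\P[\Omega,\ g_{s_0}=g]$. Then $|\nu_0|\ge1-n^{-5}$. For any $t$, the probability $\P[g_ty\in\cS]$ depends only on $|y|$, and its sum over all $y$ is $|\cS|$. For central $y$ it is therefore at most
\[
|\cS|\Big/\binom n{|y|}\le2^{0.1n-0.46n}\le2^{-n/3}.
\]
Applying the Markov property at the first time that $g_tx$ is central gives $\nu_0\{g:gx\in\cS\}\le2^{-n/3}$. The same argument applies to $g^{-\top}x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:var}]
Let $g_t'$ be obtained from $g_t$ by resampling one given step, and let $\iota_t'=-\log\mu_t(g_t')$. The difference $g_t'-g_t$ has rank at most 2, so it takes at most $2^{4n}$ values. Since $\P[g_t=y,\ g_t'=y']\le\mu_t(y)$, we have
\[
\E\big[2^{\iota_t-\iota_t'}\big]=\sum_{y,y'}\P[g_t=y,\ g_t'=y']\,\frac{\mu_t(y')}{\mu_t(y)}\le2^{4n}.
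\]
Hence $\P[\iota_t-\iota_t'>4n+x]\le2^{-x}$ for all $x>0$. The difference $\iota_t-\iota_t'$ has a symmetric law, so $\E(\iota_t-\iota_t')^2=O(n^2)$. The Efron--Stein inequality, applied to the $t$ independent steps, completes the proof.
\end{proof}

\end{document}
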